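\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[a4paper,margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\lv}{lv}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ord}{ord}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\mt}{\mathfrak t}
\newcommand{\mm}{\mathfrak M}
\newcommand{\CC}{\mathbb C}
\newcommand{\Af}{\mathbb A}
\newcommand{\PP}{\mathbb P}
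\newcommand{\CO}{\mathcal O}
\newcommand{\CV}{\mathcal V}

\title[The conjectures of Eisenbud and Evans over arbitrary rings]{The conjectures of Eisenbud and Evans\\ over arbitrary commutative rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R$ be a commutative ring of Krull dimension $d$, not necessarily Noetherian. We prove the three conjectures of Eisenbud and Evans for $R[T]$, although this ring may have dimension $2d+1$. More generally, projective $R[T_1,\dots,T_n]$-modules of rank at least $d+n$ have unimodular elements and are cancellative. For Noetherian rings, rank $d+1$ suffices for every $n$. We show that in general the splitting bound $d+n$ is exact: for all $d,n\ge1$ there is a normal domain $R$ of dimension $d$ with a projective $R[T_1,\dots,T_n]$-module of rank $d+n-1$ that has no unimodular element. We also prove a splitting bound independent of $n$, in terms of the valuative dimension.
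\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a commutative ring of finite Krull dimension $d$. For Noetherian $R$, Eisenbud and Evans \cite{EEC} predicted that modules over $R[T]$ obey the stability bounds of a ring of dimension $d$. Their three conjectures can be stated as follows; the terms are explained in Definition \ref{def}.
\begin{enumerate}[1.]
\item A finitely presented $R[T]$-module $M$ with $\mu_\q(M)\ge d+1$ at every prime $\q$ has a basic element.
\item A projective $R[T]$-module of rank at least $d+1$ is cancellative.
\item A finitely generated $R[T]$-module $M$ can be generated by
$$\sup\{\mu_\q(M)+\min(d,\dim R[T]/\q):\q\in\Supp M\}$$
elements.
\end{enumerate}
The original form of the third conjecture omits the primes with $\dim R[T]/\q=d+1$ instead of truncating at $d$. For Noetherian $R$, the number above never exceeds the original one. The conjectures were proved by Sathaye \cite{Sat}, Mohan Kumar \cite{MK} and Plumstead \cite{P}. Banerjee \cite{Ban} extended them to the geometric subrings of $R[T]$, a class of Noetherian rings that includes Rees algebras.

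All of this work needs the Noetherian hypothesis. Without it, $\dim R[T]$ can be any integer from $d+1$ to $2d+1$ \cite{Sei}, so the conjectures can ask for a gain of $d+1$ over the general theory. We prove that they hold nevertheless, for every commutative ring. We then determine exactly how the splitting bound depends on the number of variables, and here the answer differs from the Noetherian one.

\subsection{Literature survey}
For Noetherian $R$, further variables cost nothing. Projective $R[T_1,\dots,T_n]$-modules of rank at least $d+1$ have unimodular elements by Bhatwadekar and Roy \cite{BR}, and they are cancellative by Rao \cite{Rao}. Lindel \cite{Lin} gave a uniform treatment of both theorems. For results on subrings of $R[T]$, see \cite{Ban,BBS}.

Heitmann \cite{Hei} removed the Noetherian hypothesis from the classical theorems on basic elements and generators. Coquand, Lombardi and Quitt\'e \cite{CLQ} developed this theory further, using boundary ideals. Applied to $R[T]$ with its Krull dimension, these theorems can require rank $2d+2$.

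Sharper statements about polynomial rings were known for special base rings or special modules. Projective modules are extended when $R$ is zero-dimensional or a Pr\"ufer domain \cite{BC,LS}. For arbitrary $R$, Yengui \cite{Y1,Y2} proved that stably free $R[T]$-modules of rank at least $d+1$ are free, which is the second conjecture for free modules. To our knowledge, the three conjectures were otherwise open for general $R$, even when $d=1$. Nor do we know of an earlier counterexample to the Bhatwadekar--Roy bound over a non-Noetherian ring.

\subsection{Our approach}
We keep Plumstead's plan of working separately over $R_s$ and over $R_{1+sR}$. His generalized dimension functions are not available, since a closed set may have infinitely many components. We replace them by a general position property, which we call the \emph{level}. Our main estimate, Proposition \ref{chain}, says that the level only sees chains of primes along which the residual transcendence degree does not increase. This discards the long chains in $R[T]$. The proof refines the boundary induction of \cite{Hei,CLQ}.

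Noetherian induction is replaced by the choice of a minimal counterexample. For patching we use the substitution $T\mapsto cT$, in the manner of Lindel \cite{Lin}. Our treatment of torsion follows \cite{MK,P}.

The counterexamples come from a ring of rational functions on $\CC^r$, namely those that are constant on the polar locus of the volume form on every model. This ring has dimension one, but a residue still detects a class of codimension $r$ in its polynomial ring in $r$ variables. The description of Bass's $NK$-groups by cohomology of differential forms in \cite{CHWW} suggested the construction. Our proof does not use that description.

\subsection{Main results}
The case $n=1$ of the first theorem consists of the three conjectures.

\begin{maintheorem}\label{A}
Let $R$ be any commutative ring of dimension $d$, and let $A=R[T_1,\dots,T_n]$ with $n\ge1$.
\begin{enumerate}[\rm(1)]
\item A finitely presented $A$-module $M$ with $\mu_\q(M)\ge d+n$ for all $\q$ has a basic element.
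\item A projective $A$-module of rank at least $d+n$ is cancellative.
\item A finitely generated $A$-module $M$ can be generated by
$$\sup\{\mu_\q(M)+\min(d+n-1,\dim A/\q):\q\in\Supp M\}$$
elements.
\end{enumerate}
\end{maintheorem}

We prove this for a larger class of algebras. It contains the geometric subrings of $R[T]$ considered in \cite{Ban}, and also non-Noetherian symbolic Rees algebras (Example \ref{ex}).

The next theorem contains that of Bhatwadekar and Roy, because the valuative and Krull dimensions of a Noetherian ring agree.

\begin{maintheorem}\label{B}
If $R$ has finite valuative dimension $v$, then for every $n$, a projective $R[T_1,\dots,T_n]$-module of rank at least $v+1$ has a unimodular element.
\end{maintheorem}

\begin{maintheorem}\label{C}
For all $d,n\ge1$ there are a normal domain $R$ of dimension $d$ and a projective $R[T_1,\dots,T_n]$-module of rank $d+n-1$ with no unimodular element.
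\end{maintheorem}

Thus, among all rings of dimension $d\ge1$, the least rank that guarantees a free summand of rank one over $R[T_1,\dots,T_n]$ is exactly $d+n$. In particular, no bound in terms of $d$ alone works for all $n$.

Section \ref{s2} develops the level and the patching lemma. Section \ref{s3} proves Theorems \ref{A}(1) and \ref{B}. Sections \ref{s4} and \ref{s5} prove the other two parts of Theorem \ref{A}. Section \ref{s6} proves Theorem \ref{C}.

\section{Preliminaries}\label{s2}

This section sets up the general position and patching arguments used in the next three sections.

\smallskip
\noindent\textbf{Convention.} Rings are commutative and are not assumed Noetherian. Modules are finitely generated, except for submodules and modules of homomorphisms. We write $k(\q)$ for the residue field at a prime $\q$. We fix a ring $R$ of dimension at most $d$, an integer $n\ge1$, and an $R$-algebra $B$ generated by $n-1$ elements. We put
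$$\delta=d+n-1.$$

\begin{definition}\label{geo}
A $B$-algebra $A$ is \emph{geometric} if there is $s_0\in B$ such that $A_{s_0}\cong B_{s_0}[T]$ as $B$-algebras and $\dim A/s_0A\le\delta$. We fix such an element and isomorphism. We write $\mt$ for the kernel of the map $A\to B_{s_0}$ given by $T\mapsto0$.
\end{definition}

\begin{example}\label{ex}
(1) The ring $R[T_1,\dots,T_n]$ is geometric over $R[T_1,\dots,T_{n-1}]$, with $s_0=1$.

(2) Let $R=B$ be Noetherian and $n=1$. Let $R\subset A\subset R[T]$ be any ring with $A_{s_0}=R_{s_0}[T]$ for a non-zero divisor $s_0\in R$. The quotient of $A$ by a minimal prime lies between $R/\p$ and $(R/\p)[T]$ for some $\p$, so it has valuative dimension at most $d+1$. Hence $\dim A/s_0A\le d$, and $A$ is geometric. This covers the symbolic Rees algebra of any ideal containing a non-zero divisor.

(3) If $A$ is geometric over $B$ and $I\subset B$ is an ideal, then $A/IA$ is geometric over $B/I$.
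\end{example}

\begin{definition}\label{def}
Let $M$ be a module over a ring $C$.
\begin{enumerate}[(1)]
\item The \emph{fibre} of $M$ at $\q$ is $M\otimes k(\q)$, and $\mu_\q(M)$ is its dimension. An element is \emph{basic on} $X\subset\Spec C$ if it is nonzero in the fibre at each point of $X$. It is \emph{basic} if this holds for $X=\Spec C$.
\item For $M$ projective, the \emph{order ideal} of $m\in M$ is $O(m)=\{\phi(m):\phi\in M^*\}$. The element $m$ is basic exactly when $O(m)=C$, and it is then called \emph{unimodular}.
\item A projective module $P$ is \emph{cancellative} if $C\oplus P\cong C\oplus Q$ implies $P\cong Q$.
\item We put $e(M)=\sup\{\mu_\q(M)+\min(\delta,\dim C/\q):\q\in\Supp M\}$, with $e(0)=0$.
\item The \emph{valuative dimension} $\dim_vC$ is the supremum of the dimensions of the valuation rings $V$ with $C/\q\subset V\subset k(\q)$, as $\q$ varies. One has $\dim C\le\dim_vC$, with equality for Noetherian $C$ \cite{Jaf}.
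\end{enumerate}
\end{definition}

We use the constructible topology on $\Spec C$, and call its closed sets \emph{patches}. This topology is compact. The Zariski closure of a patch $X$ consists of the primes that contain a member of $X$ \cite{Hoc}. A subset is \emph{affine} if it is the image of $\Spec S^{-1}(C/I)$ for an ideal $I$ and a multiplicative set $S$. Affine sets are patches, and finite intersections of affine sets are affine. We write $D(a)$ for the complement of $V(a)$.

\begin{definition}
Let $X\subset\Spec C$ and $k\ge-1$. We say that $X$ has \emph{level at most} $k$, and write $\lv X\le k$, if for all $a,b_0,\dots,b_k\in C$ there are $x_0,\dots,x_k\in C$ with
$$X\cap D(a)\cap V(b_0+ax_0,\dots,b_k+ax_k)=\emptyset.$$
\end{definition}

This condition passes to subsets and to larger $k$. For $k=-1$ it says that $X$ is empty.

\begin{lemma}\label{sum}
Let $X$ be a patch and $J$ a subset of $C$. If $X\cap V(J)$ and all the sets $X\cap D(f)$, $f\in J$, have level at most $k$, then $\lv X\le k$.
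\end{lemma}

\begin{proof}
Let $a\in C$ and $b\in C^{k+1}$. After adding an element of $aC^{k+1}$ to $b$, the patch $X\cap D(a)\cap V(b)$ misses $V(J)$. By compactness it misses $V(f_1,\dots,f_u)$ for some $f_i\in J$.

Since $\lv(X\cap D(f_u))\le k$, there is $b'\in b+af_uC^{k+1}$ with no zero on $X\cap D(af_u)$. On $V(f_u)$ the rows $b$ and $b'$ agree. Therefore $X\cap D(a)\cap V(b')$ misses $V(f_1,\dots,f_{u-1})$. We repeat this until no $f_i$ is left.
\end{proof}

The following estimate replaces the generalized dimension functions of \cite{P}.

\begin{proposition}\label{chain}
Let $X\subset\Spec C$ be affine. Let $\tau:X\to\mathbb N$ be a bounded function such that each set $\{\tau\ge m\}$ is a patch. Call a chain $\q_0\subsetneq\dots\subsetneq\q_l$ in $X$ monotone if $\tau(\q_0)\ge\dots\ge\tau(\q_l)$. If every monotone chain has length at most $k$, then $\lv X\le k$.

In particular, taking $\tau=0$, the level of an affine set is at most its Krull dimension.
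\end{proposition}

\begin{proof}
We use induction on $k$ and, for fixed $k$, on the maximum $m$ of $\tau$. The empty set needs no argument.

Let $J$ be the ideal of functions vanishing on the patch $\{\tau=m\}$. For $f\in J$ we have $\tau<m$ on $X\cap D(f)$, so this set has level at most $k$. By Lemma \ref{sum} we may replace $X$ by $X\cap V(J)$. Now every member of $X$ contains a member at which $\tau=m$.

Let $a,b_0,\dots,b_k\in C$. Let $J'$ be the ideal of functions vanishing on $X\cap D(b_0)$, and put $X'=X\cap V(b_0)\cap V(J')$. A prime in $X'$ properly contains a member of $X\cap D(b_0)$. Hence it properly contains a member of $X$ at which $\tau=m$. So every monotone chain in $X'$ extends downwards to a longer monotone chain in $X$. By induction, $\lv X'\le k-1$.

We can therefore choose $x_1,\dots,x_k$ so that the affine set
$$Y=X\cap D(a)\cap V(b_0,b_1+ax_1,\dots,b_k+ax_k)$$
misses $V(J')$. Then $J'$ generates the unit ideal in the ring $S^{-1}(C/I)$ defining $Y$. Clearing denominators gives $x_0\in J'$ with no zero on $Y$.

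The function $b_0+ax_0$ agrees with $b_0$ on $X\cap D(b_0)$, and with $ax_0$ on $Y$. It has no zero on either set. Thus the functions $b_i+ax_i$, $0\le i\le k$, have no common zero on $X\cap D(a)$.
\end{proof}

\noindent\textbf{Notation.} Let $A$ be a geometric $B$-algebra. For $s\in s_0B$, put
$$X_s=D(s)\cap\big(V(\mt)\cup\Spec A_{1+sB}\big)\subset\Spec A.$$

\begin{lemma}\label{small}
The following subsets of $\Spec A$ have level at most $\delta$:
\begin{enumerate}[\rm(a)]
\item an affine subset of $D(s_0)$ whose image in $\Spec B$ contains no maximal ideal;
\item an affine subset of $D(s_0)$ whose image in $\Spec B$ contains no minimal prime;
\item $D(s)\cap V(h)$, where $s\in s_0B$ and $h\in B_s[T]$ is monic;
\item $V(s_0)$, $V(\mt)$, and $X_s$ for $s\in s_0B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Regard $D(s_0)$ as a locally closed subset of $\Spec R[T_1,\dots,T_n]$, with $T_n=T$. For $\q\in D(s_0)$ lying over $\p\in\Spec R$, let $\tau(\q)$ be the transcendence degree of $k(\q)$ over $k(\p)$.

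Suppose $\tau(\q)<m$. For each set of $m$ variables, $\q$ contains a polynomial over $R$ in those variables with a coefficient outside $\q$. These finitely many conditions define a constructible set that contains $\q$ and on which $\tau<m$. Hence $\{\tau\ge m\}$ is a patch.

Put $w(\q)=\dim R/\p+\tau(\q)$, an integer between $0$ and $d+n$. It decreases strictly along a monotone chain. Indeed, at each step either $\p$ grows, or $\p$ stays the same and $\tau$ drops. By Proposition \ref{chain}, an affine set has level at most $\delta$ if $w$ omits one of the values $0$ and $d+n$ on it.

If $w(\q)=0$, then $\q$ lies over a maximal ideal of $B$. If $w(\q)=d+n$, then $\q=\p[T_1,\dots,T_n]$ with $\p$ minimal. In that case $\q$ lies over a minimal prime of $B$ and contains no monic polynomial in $T$. This proves (a), (b) and (c).

The set $V(s_0)$ has Krull dimension at most $\delta$. For $V(\mt)$, apply Lemma \ref{sum} with $J=\{s_0\}$ and use (c) with $h=T$. Finally, a prime of $B$ that misses both $s$ and $1+sB$ is not maximal. So (a) applies to $\Spec A_{s(1+sB)}$, and Lemma \ref{sum} with $J=\mt$ gives the bound for $X_s$.
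\end{proof}

We next pass from rows to modules.

\begin{lemma}\label{gp}
Let $X\subset\Spec C$ be a patch, and let $\mathcal L$ be a set of affine-linear forms $C^e\to C$. Let $\Lambda(\q)\subset k(\q)^e$ be their common zero set at $\q$. Suppose that for each $k\ge0$ the set
$$X^{(k)}=\{\q\in X:\Lambda(\q)\text{ is nonempty of codimension }k\}$$
has level at most $k-1$. Then there is $x\in C^e$ whose value at each $\q\in X$ lies outside $\Lambda(\q)$.
\end{lemma}

\begin{proof}
Let $Z(x)$ be the patch of all $\q\in X$ at which $x$ lies in $\Lambda(\q)$. Let $I_k$ be the ideal generated by the $k\times k$ minors of the linear parts of the forms. Since $X^{(0)}$ is empty, $Z(x)$ always misses $V(I_1)$. Also $I_{e+1}=0$. So it suffices to show that if $Z(x)$ misses $V(I_k)$, then we can change $x$ so that $Z(x)$ misses $V(I_{k+1})$.

By compactness, $Z(x)\cap V(I_{k+1})$ misses $V(f_1,\dots,f_u)$ for certain $k\times k$ minors $f_i$. Suppose that $f=f_u$ comes from the forms $\ell_1,\dots,\ell_k$. By Cramer's rule, for any $y\in C^k$ there is $x'\in x+fC^e$ with $\ell_i(x')=\ell_i(x)+f^2y_i$ for all $i$. Choose $y$ so that these $k$ functions have no common zero on $X^{(k)}\cap D(f)$.

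A point of $Z(x')\cap V(I_{k+1})\cap D(f)$ would be such a zero, so there is none. On $V(f)$, the vectors $x$ and $x'$ agree. Hence $Z(x')\cap V(I_{k+1})$ misses $V(f_1,\dots,f_{u-1})$, and we repeat the argument.
\end{proof}

\begin{corollary}\label{basic}
Let $s,a\in C$, and let $X\subset D(s)$ be a patch of level at most $k$. Let $M$ be a $C$-module such that $M_s$ is projective, of rank greater than $k$ at each point of $X$. If $m\in M$ is basic on $X\cap V(a)$, then $m+am'$ is basic on $X$ for some $m'\in M$.
\end{corollary}

\begin{proof}
Let $g_1,\dots,g_e$ generate $M$. Apply Lemma \ref{gp} to the forms $\phi(m+a\sum x_ig_i)$, where $\phi\in(M_s)^*$, after clearing denominators. For $\q\in X$, the set $\Lambda(\q)$ is empty if $a\in\q$. Otherwise it has codimension $\mu_\q(M)>k$.
\end{proof}

The patching lemma below is a form of the substitution argument in \cite{Lin}.

\begin{lemma}\label{patch}
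Let $A$ be an algebra over a ring $C$. Let $s\in C$ satisfy $A_s=C_s[T]$, and let $t\in1+sC$. Let $F,G$ be $A$-modules with $F$ projective, and suppose that $F_s=F_0[T]$ and $G_s=G_0[T]$ are extended from $C_s$.

Let $\alpha:F_t\to G_t$ and $\alpha_0:F_0\to G_0$ be homomorphisms that agree modulo $T$ over $C_{st}$. If both are injective (respectively surjective, bijective) on all fibres, then some $\beta:F\to G$ has the same property. When $A=C[T]$, we can choose $\beta$ to agree with $\alpha$ and $\alpha_0$ modulo $T$.
\end{lemma}

\begin{proof}
Put $H=\Hom_A(F,G)$ and $H_0=\Hom(F_0,G_0)$, so that $H_s=H_0[T]$. In $H_{st}$ we can write
$$\alpha=\alpha_0+t^{-k}\sum_{i\ge1}h_iT^i\qquad(h_i\in H_0).$$
Choose $l$ so that each $s^lh_iT^i$ comes from $sH$, or from $sTH$ when $A=C[T]$. Choose $c=t^{k+1}c'$ with $c'\in C$ and $c\equiv1\pmod{s^l}$. Put
$$\beta_1=\alpha_0+\sum_{i\ge1}tc'c^{i-1}h_iT^i\in H_s.$$
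In $H_{st}$ we have $\beta_1=\alpha(cT)$. Thus $\beta_1-\alpha=t^{-k}\sum(c^i-1)h_iT^i$ comes from an element $\epsilon$ of $sH_t$, or of $sTH_t$ when $A=C[T]$. The maps $\beta_1$ and $\alpha+\epsilon$ glue to some $\beta\in H$.

On fibres over $V(s)$, the map $\beta$ equals $\alpha$. On fibres over $V(t)$, it equals $\alpha_0$. Over $D(st)$, it is the base change of $\alpha$ along $T\mapsto cT$. So it has the required property everywhere.
\end{proof}

\begin{corollary}\label{extend}
Let $A$ be a geometric $B$-algebra, let $s\in s_0B$, and let $M$ be an $A$-module with $M_s$ free. Suppose that $\alpha:A^e\to M$ is injective (respectively surjective) on the fibres over $V(s)\cup X_s$. Then some $\beta:A^e\to M$ has this property on all fibres.
\end{corollary}

\begin{proof}
The set where the property fails for $\alpha$ is a closed subset of $D(s)$, and it misses $\Spec A_{s(1+sB)}$. So it lies in $V(t)$ for some $t\in1+sB$. The reduction $\alpha_0$ of $\alpha_s$ modulo $T$ has the property, because $D(s)\cap V(\mt)\subset X_s$. Now apply Lemma \ref{patch}.
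\end{proof}

\section{Existence of basic elements}\label{s3}

Here we prove the first conjecture, and then Theorem \ref{B}. The next lemma is due to Heitmann \cite{Hei}. We include its proof because the same scheme is used again.

\begin{lemma}\label{heit}
Let $\dim C\le k$, and let $M$ be a finitely presented $C$-module with $\mu_\q(M)>k$ for all $\q$. Then $M$ has a basic element.
\end{lemma}

\begin{proof}
Call an ideal $I$ bad if no element of $M$ is basic on $V(I)$. An element $m$ fails to be basic exactly where $\mu_\q(M/Cm)=\mu_\q(M)$. This set is constructible, as one sees from Fitting ideals. By compactness, the union of a chain of bad ideals is bad.

If the lemma fails, there is a maximal bad ideal. It is proper and radical, and we divide by it. The localization of $C$ at a minimal prime is now a field, so $M_f$ is free for some $f\ne0$. By maximality, some $m$ is basic on $V(f)$. By Proposition \ref{chain} and Corollary \ref{basic}, some $m+fm'$ is basic on $D(f)$. This element is basic everywhere, a contradiction.
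\end{proof}

\begin{theorem}\label{thm1}
Let $A$ be a geometric $B$-algebra. Let $M$ be a finitely presented $A$-module with $\mu_\q(M)\ge d+n$ for all $\q$. Then $M$ has a basic element.
\end{theorem}

\begin{proof}
Suppose not. As in Lemma \ref{heit}, there is an ideal $I\subset B$ maximal among those for which $M/IM$ has no basic element. After dividing by $I$, the ring $B$ is reduced, and $M/sM$ has a basic element for every nonzero $s\in B$. By Lemma \ref{heit}, $s_0\ne0$. Choose a minimal prime $\p$ of $B$ with $s_0\notin\p$.

\smallskip
\noindent\textbf{Step 1.} We remove the torsion. The ring $A_\p=k(\p)[T]$ is a principal ideal domain. Choose a finitely generated submodule $N\subset M$ such that $N_\p$ is the torsion submodule of $M_\p$. Then $(M/N)_\p$ is free of rank at least $d+n$. By finite presentation, $(M/N)_s$ is free of the same rank for some $s\in s_0B\setminus\p$.

Put $M'=M/sN$. Then $M'_s$ is free and $M'/sM'=M/sM$. Any lift to $M$ of a basic element of $M'$ is basic, so it suffices to treat $M'$.

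\smallskip
\noindent\textbf{Step 2.} Choose $m\in M'$ basic on $V(s)$. By Lemma \ref{small}, $\lv X_s\le d+n-1$. By Corollary \ref{basic}, some $m+sm'$ is basic on $X_s$, and it is still basic on $V(s)$. Corollary \ref{extend}, with $e=1$, gives a basic element of $M'$. This is a contradiction.
\end{proof}

A ring $C$ is \emph{seminormal} if, whenever $b^3=c^2$ in $C$, there is a unique $a\in C$ with $a^2=b$ and $a^3=c$. Normal domains are seminormal.

\begin{corollary}\label{semi}
If $R$ is seminormal of dimension at most one, then every projective $R[T]$-module is extended from $R$.
\end{corollary}

\begin{proof}
We may assume that the module has constant positive rank. By Theorem \ref{thm1}, it is the direct sum of an invertible module and a free module. Invertible $R[T]$-modules are extended, by Swan's theorem on seminormal rings \cite{Swa}.
\end{proof}

For Theorem \ref{B}, write $C\langle T\rangle$ for the localization of $C[T]$ at the monic polynomials. The following fact is well known; compare \cite{BC}.

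\begin{lemma}\label{val}
If $\dim_vC\le v$, then $\dim_vC\langle T\rangle\le v$.
\end{lemma}

\begin{proof}
Let $V'$ be a valuation ring of a residue field of $C\langle T\rangle$ that contains the image of $C\langle T\rangle$. Let $V$ be its intersection with the corresponding residue field of $C$. Let $k'$ and $k$ be the residue fields of $V'$ and $V$. Abhyankar's inequality gives
$$\dim V'+\operatorname{trdeg}(k'/k)\le\dim V+1.$$
If $\dim V'>v$, then $\dim V=v$ and $k'/k$ is algebraic. No proper valuation ring of $k$ contains the image of $C$, since its inverse image in $V$ would have dimension greater than $v$. Hence $k$, and therefore $k'$, is integral over $C$. So some monic polynomial in $T$ vanishes in $k'$. But monic polynomials are units of $V'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Put $A=R[T_1,\dots,T_n]$, and let $P$ be projective of rank greater than $v$. The case $n=0$ follows from Lemma \ref{heit}. By induction, it suffices to lift a given unimodular element $u\in P/T_nP$ to a unimodular element of $P$.

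Suppose this is impossible. Choose $I\subset R$ maximal among the ideals for which no lift of $u$ is basic on $V(IA)$, and divide by it. Then $R$ is nonzero and reduced. By the Quillen--Suslin theorem \cite{Q,Lam} at a minimal prime, $P_s$ is free for some nonzero $s\in R$. By maximality, some lift $p$ of $u$ is basic on $V(s)$, and hence on $V(sT_n)$.

Order the monomials lexicographically, with $T_1>\dots>T_n$. Let $\Sigma$ be the set of polynomials with leading coefficient $1$. Then $\Sigma^{-1}A=R\langle T_n\rangle\cdots\langle T_1\rangle$ has dimension at most $v$, by Lemma \ref{val}. By Corollary \ref{basic}, after adding an element of $sT_nP$ to $p$, the order ideal $O(p)$ meets $\Sigma$.

For $r_1\gg\dots\gg r_{n-1}\gg1$, put $C=R[T_1-T_n^{r_1},\dots,T_{n-1}-T_n^{r_{n-1}}]$. Then $A=C[T_n]$, and $O(p)$ contains a monic polynomial in $T_n$ over $C$. Thus $A/O(p)$ is finite over $C$. Since $s$ is a unit in $A/O(p)$, the ideal $O(p)$ contains some $t\in1+sC$. Lemma \ref{patch}, applied to $p$ and $u$, now gives a unimodular lift of $u$. This is a contradiction.
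\end{proof}

\section{Cancellation of projective modules}\label{s4}

We turn to the second conjecture. The following familiar transformation has a congruence property that we need.

\begin{lemma}\label{trans}
Let $P$ be a projective $C$-module and $(a,p)\in C\oplus P$. Suppose that $q\in P$ and $\phi\in P^*$ satisfy $\phi(p+aq)=1$. Let $\sigma$ be the automorphism of $C\oplus P$ obtained by applying, in order,
\begin{gather*}
(x,y)\mapsto(x,y+xq),\qquad (x,y)\mapsto(x+(1-a)\phi(y),y),\\
(x,y)\mapsto(x,y-x(p+aq)).
\end{gather*}
Then $\sigma(a,p)=(1,0)$. If $(a,p)\equiv(1,0)$ modulo an ideal, then $\sigma$ is the identity modulo that ideal.
\end{lemma}

\begin{proof}
The first assertion is a direct computation. For the second, the middle map becomes the identity, and the other two become inverse to each other.
\end{proof}

\begin{theorem}\label{thm2}
Let $A$ be a geometric $B$-algebra. Every projective $A$-module $P$ of rank at least $d+n$ is cancellative.
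\end{theorem}

\begin{proof}
Let $(a,p)\in A\oplus P$ be unimodular, and put $Q=(A\oplus P)/A(a,p)$. We must show that $Q\cong P$.

\smallskip
\noindent\textbf{Step 1.} We have $\lv V(\mt)\le\delta$. By Corollary \ref{basic}, some $p+aq$ is unimodular modulo $\mt$. The three maps of Lemma \ref{trans} over $A/\mt$ lift to automorphisms of $A\oplus P$. So we may assume that $(a,p)\equiv(1,0)$ modulo $\mt$. This identifies $Q/\mt Q$ with $P/\mt P$.

\smallskip
\noindent\textbf{Step 2.} Let $U\subset\Spec B$ be the set of primes $\p\not\ni s_0$ such that $P_\p$ and $Q_\p$ are free over $B_\p[T]$. This set is open. It contains every minimal prime $\p\not\ni s_0$, because $\p B_\p$ is then a nil ideal and $k(\p)[T]$ is a principal ideal domain.

Let $J=\{s\in s_0B:D(s)\subset U\}$. This is an ideal, and $V(J)$ is the complement of $U$. Quillen's patching theorem \cite{Q}, valid over any commutative ring, says that a finitely presented module over a polynomial ring is extended if it is so locally on the base. Hence $P_s$ and $Q_s$ are extended from $B_s$ for all $s\in J$.

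We claim that $X=\Spec A_{1+J}$ has level at most $\delta$. Lemma \ref{small}(b) applies to $V(JA)\cap D(s_0)$. Together with Lemmas \ref{small}(d) and \ref{sum}, this gives $\lv V(JA)\le\delta$. For $f\in J$, a prime of $B$ that misses both $f$ and $1+J$ is not maximal. So Lemma \ref{small}(a) applies to $X\cap D(f)$. The claim follows from Lemma \ref{sum}.

\smallskip
\noindent\textbf{Step 3.} By Corollary \ref{basic}, some $p+aq$ is basic on $X$. Its order ideal then contains an element $t=1-s$ with $s\in J$. Lemma \ref{trans} over $A_t$ gives an isomorphism $\alpha:Q_t\to P_t$ that is the identity modulo $\mt$.

Identify $Q_s$ and $P_s$ with the extensions of their reductions modulo $T$. These reductions were identified with each other in Step 1. Lemma \ref{patch}, with $\alpha_0$ the identity, gives a map $Q\to P$ that is bijective on all fibres. It is an isomorphism, since both modules are projective.
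\end{proof}

\section{Efficient generation of modules}\label{s5}

We now prove the third conjecture. Finite presentation is not needed here. We begin with a relative form of the Forster--Swan bound.

\begin{lemma}\label{fs}
Let $M$ be a $C$-module, $N\subset M$ a submodule, and $e\ge e(M)$. Let $X$ be a patch of level at most $\delta$. If $m_1,\dots,m_e\in M$ generate $M/N$, then we can add elements of $N$ to them so that they generate $M_\q$ for every $\q\in X$.
\end{lemma}

\begin{proof}
Choose $y_1,\dots,y_u\in N$ that generate $M$ together with the $m_i$. We treat the modules $M/(y_1,\dots,y_j)$ in turn, for $j=u-1,\dots,0$. Passing to a quotient does not increase $e(M)$. So we may assume that $m_1,\dots,m_e$ and a single $y\in N$ generate $M_\q$ for all $\q\in X$.

To each relation $c_0y+\sum c_im_i=0$, attach the form $\ell(x)=c_0-\sum c_ix_i$. Then
$$\ell(x)y+\sum c_i(m_i+x_iy)=0.$$
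So the elements $m_i+x_iy$ generate $M_\q$ as soon as some $\ell(x)$ lies outside $\q$. It remains to check the hypothesis of Lemma \ref{gp} for these forms.

At $\q\in X$, the relations span a space of dimension $e+1-\mu_\q(M)$. If $\Lambda(\q)$ is nonempty, this number is its codimension. Thus $X^{(k)}$ is empty for $k>e$. For $k\le e$ it lies in $X\cap Y$, where
$$Y=\{\q:\mu_\q(M)\ge e+1-k\}$$
is a closed subset of $\Supp M$. If $k-1\ge\delta$, we use the bound on $\lv X$. If $k-1<\delta$, the definition of $e(M)$ gives $\dim Y\le k-1$, and we use Proposition \ref{chain}.
\end{proof}

\begin{theorem}\label{thm3}
Let $A$ be a geometric $B$-algebra. Every finitely generated $A$-module $M$ is generated by $e(M)$ elements.
\end{theorem}

\begin{proof}
Put $e=e(M)$, and suppose that $M$ is not generated by $e$ elements. Since $M$ is finitely generated, Zorn's lemma lets us replace it by a quotient that is not generated by $e$ elements, while all its proper quotients are. We still have $e(M)\le e$.

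Divide $B$ and $A$ by the annihilator of $M$ in $B$. Then $M/sM$ is generated by $e$ elements for each nonzero $s\in B$. It follows that $B$ is reduced. Also $s_0\ne0$, since otherwise Lemma \ref{fs} would apply with $X=\Spec A$ and $N=M$.

\smallskip
\noindent\textbf{Step 1.} We show that $M_\p$ is free over $k(\p)[T]$ for every minimal prime $\p\not\ni s_0$ of $B$. Suppose not. Then there are $y\in M$, $s\in s_0B\setminus\p$ and a monic $h\in B_s[T]$ such that $y\ne0$ in $M_\p$ and $hy=0$ in $M_s$.

The submodule $N=Asy$ is nonzero, so $M/N$ is generated by $e$ elements. Outside $X=D(s)\cap V(h)$, the image of $N$ in each fibre of $M$ is zero. Hence any lifts of these generators generate $M$ outside $X$. By Lemmas \ref{small}(c) and \ref{fs}, suitable lifts also generate $M$ on $X$. This is a contradiction.

\smallskip
\noindent\textbf{Step 2.} Among the minimal primes $\p\not\ni s_0$, choose one for which the rank $r$ of $M_\p$ is least. For some $s\in s_0B\setminus\p$ there is a surjection $A_s^r\to M_s$. By Step 1 and the choice of $r$, it is an isomorphism over every minimal prime of $B_s$. Since $B_s$ is reduced, the surjection is injective. Thus $M_s$ is free.

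\smallskip
\noindent\textbf{Step 3.} Choose $e$ elements that generate $M/sM$. By Lemmas \ref{small}(d) and \ref{fs}, we can modify them by elements of $sM$ so that they generate $M$ on $X_s$. They still generate $M$ on $V(s)$. Corollary \ref{extend} gives a surjection $A^e\to M$, a contradiction.
\end{proof}

Theorems \ref{thm1}, \ref{thm2} and \ref{thm3} together prove Theorem \ref{A}.

\section{Optimality of the bounds}\label{s6}

In this section we construct the rings of Theorem \ref{C}. Fix $r\ge2$, and put
$$F=\CC(x_1,\dots,x_r),\qquad\omega=dx_1\wedge\dots\wedge dx_r.$$
A \emph{model} is a smooth projective variety $W$ with function field $F$. Let $\Pi_W\subset W$ be the union of the prime divisors along which $\omega$ has a pole. Let $\CV$ be the set of valuations defined by such divisors, on all models. We define
$$\mm=\{f\in F:v(f)>0\text{ for all }v\in\CV\},\qquad R_r=\CC+\mm.$$

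Regular forms pull back to regular forms. So the centre on $W$ of any $v\in\CV$ lies in $\Pi_W$. Consequently, if $f\in F$ defines a morphism $W\to\PP^1$, then
\begin{equation}\label{crit}
f\in\mm\iff f(\Pi_W)=\{0\}.
\end{equation}

\begin{lemma}\label{bound}
Let $g=x_1^{r+1}+\dots+x_r^{r+1}$. Then $1/g\in\mm$. Moreover, if $f\in\mm$ and $b\in F$, then $f^kb\in\mm$ for all large $k$.
\end{lemma}

\begin{proof}
Let $v\in\CV$. Suppose that, in local coordinates $z_i$ at a closed point of its centre on some model, $\omega$ is a unit times $\prod z_i^{a_i}\cdot\bigwedge dz_i/z_i$. The form $\bigwedge dz_i/z_i$ has at most a simple pole along $v$. Hence
\begin{equation}\label{ineq}
\sum a_iv(z_i)\le\ord_v(\omega)+1\le0.
\end{equation}
For a divisor $E$, write $v(E)$ for the value of a local equation at the centre of $v$.

On $\PP^r$, the divisor of $\omega$ is $-(r+1)H$, where $H$ is the hyperplane at infinity. Near $H$, the closure $G$ of $\{g=0\}$ is smooth and transversal to $H$. So \eqref{ineq} gives $v(G)\le rv(H)$. Therefore
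$$v(1/g)=(r+1)v(H)-v(G)\ge v(H)>0.$$

For the second assertion, assume $b\ne0$. Choose a model $W$ on which $f$ is a morphism, and on which the divisors of $\omega$ and $b$ are supported on a simple normal crossing divisor $\sum E_i$. Put $a_i=\ord_{E_i}(\omega)+1$, and for $v\in\CV$ put
$$\sigma(v)=\sum_{a_i\le0}v(E_i).$$
Then $\sigma(v)>0$, since the centre of $v$ lies in $\Pi_W$. By \eqref{ineq}, the sum of the remaining $v(E_i)$ is at most a constant times $\sigma(v)$. So $|v(b)|\le c\,\sigma(v)$ with $c$ independent of $v$. By \eqref{crit}, $f$ is regular near $\Pi_W$ and vanishes on it, so $v(f)\ge\sigma(v)$. Any $k>c$ will do.
\end{proof}

\begin{proposition}\label{ring}
The ring $R_r$ is a normal local domain of dimension one, with maximal ideal $\mm$ and fraction field $F$.
\end{proposition}

\begin{proof}
If $f\in\mm$, then $f/(1+f)\in\mm$, so $1+f$ is a unit. Thus $R_r$ is local. By Lemma \ref{bound}, $\mm\ne0$, and $R_r[1/f]=F$ for each nonzero $f\in\mm$. So $\mm$ is the only nonzero prime.

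Let $b\in F$ be integral over $R_r$. Then $v(b)\ge0$ for all $v\in\CV$, and hence $h(b)\in\mm$ for some monic polynomial $h$ over $\CC$. Choose a model $W\to\PP^r$ on which $b$ is a morphism and the divisor of $\omega$ has simple normal crossings.

We apply the Koll\'ar--Shokurov connectedness theorem \cite[Theorem 5.48]{KM} to $\Delta=-\operatorname{div}\omega$. Since $K_W+\Delta\sim0$ and $\Delta$ has effective image on $\PP^r$, the theorem says that the part of $\Delta$ with coefficients at least one meets each fibre in a connected set. This part is supported on $\Pi_W$, which maps onto $H$. So $\Pi_W$ is connected.

By \eqref{crit}, $b$ maps $\Pi_W$ into the finite set of roots of $h$. It is therefore a constant $\lambda$ on $\Pi_W$, and $b-\lambda\in\mm$.
\end{proof}

\noindent\textbf{Notation.} From now on, put
$$A=R_r[T_1,\dots,T_r],\qquad f=1/g(x)\in\mm,\qquad h=1-f\,g(T)\in A.$$
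Let $I$ be the kernel of the map $A\to F$ given by $T_i\mapsto x_i$.

The open sets $D(f)$ and $D(h)$ cover $\Spec A$. On the first, $A_f=F[T_1,\dots,T_r]$ and $I_f=(T_1-x_1,\dots,T_r-x_r)$. On the second, $I$ is the unit ideal, because $h\in I$. So $I$ is a finitely generated maximal ideal, and $A/I$ is a perfect module. It defines a class $z\in K_0(A)$.

To detect $z$ we use the Chern character in Hodge cohomology. For a closed subset $S$ of a smooth complex variety $Y$, the Dennis trace and the Hochschild--Kostant--Rosenberg decomposition give homomorphisms
$$\ch:K_j(Y\text{ on }S)\to H^{r-j}_S(Y,\Omega^r_Y)$$
(see \cite{Wei,CHSW}). They commute with pull-back, with enlargement of the support, and, up to sign, with boundary maps. If $S$ is cut out by part $z_1,\dots,z_r$ of a system of local coordinates, then $\ch[\CO_S]$ is a nonzero constant multiple of the fundamental class $[dz_1\wedge\dots\wedge dz_r/z_1\cdots z_r]$.

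\begin{proposition}\label{class}
The class $z$ has infinite order in $K_0(A)$.
\end{proposition}

\begin{proof}
Suppose that $mz=0$ with $m\ge1$.

\smallskip
\noindent\textbf{Step 1.} We descend to a variety. Consider the subalgebras $R'\subset R_r$ that are generated over $\CC$ by finitely many elements of $\mm$, including $f$, and satisfy $R'[1/f]=\CC[x][1/b]$ for some nonzero polynomial $b$. Their directed union is $R_r$. Indeed, given finitely many elements of $\mm$, choose a common denominator $b$ divisible by $g$, and adjoin $f^kx_i$ and $f^k/b$ for large $k$.

For such a subalgebra, put $X=\Spec R'$ and $U=X_f\subset\Af^r$. The graph $Z=\{T=x\}\subset U\times\Af^r$ is closed in $X\times\Af^r$, since $h$ vanishes on it. The perfect complex $\CO_Z$ pulls back to $A/I$. As $K_0$ commutes with directed unions, we can choose $R'$ so that $m[\CO_Z]=0$ in $K_0(X\times\Af^r)$. The localization sequence \cite[Theorem 7.4]{TT} then gives
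$$\alpha\in K_1\big((X\times\Af^r)\setminus Z\big)\quad\text{with}\quad\partial\alpha=m[\CO_Z]\in K_0(X\times\Af^r\text{ on }Z).$$

Choose a model $W$ that contains $U$ as an open subset, and on which the generators of $R'$ are morphisms to $\PP^1$. Let $W^\circ$ be the open set where these generators are regular, and put $E=W\setminus W^\circ$. The birational morphism $W^\circ\to X$ is an isomorphism over $U$. By \eqref{crit}, $\Pi_W\subset W^\circ$, and $f$ vanishes on $\Pi_W$.

Let $\bar Z$ be the closure of $Z$ in $W\times\Af^r$, and put $S=\bar Z\cup(E\times\Af^r)$. The complement of $S$ is $(W^\circ\times\Af^r)\setminus Z$, so $\alpha$ pulls back to a class $\alpha'$ on it. By localization for coherent sheaves,
\begin{equation}\label{bdry}
\partial\alpha'=m[\CO_{\bar Z}]+\beta\quad\text{in }K_0(W\times\Af^r\text{ on }S)=G_0(S),
\end{equation}
where $\beta$ comes from $G_0(E\times\Af^r)$. By homotopy invariance of $G_0$, the class $\beta$ is pulled back from $K_0(W\text{ on }E)$.

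\smallskip
\noindent\textbf{Step 2.} We apply the Chern character. Since $\dim(\bar Z\setminus Z)<r$, a general point $u\in U\subset\Af^r$ satisfies $\bar Z\cap(W\times\{u\})=\{(u,u)\}$. Let $\chi$ be $\ch$ followed by two operations: take the coefficient of $dT_1\wedge\dots\wedge dT_r$, and restrict to $T=u$. Thus $\chi$ takes values in the cohomology of the structure sheaf on open subsets of $W$, with supports.

We have $\chi(\beta)=0$, because forms pulled back from $W$ involve no $dT_i$. Near $(u,u)$, the variety $\bar Z$ is cut out by the functions $T_i-x_i$. So $\chi[\CO_{\bar Z}]$ is a nonzero multiple of
$$\eta=\Big[\frac1{(x_1-u_1)\cdots(x_r-u_r)}\Big]\in H^r_{\{u\}}(W,\CO).$$
By \eqref{bdry}, the boundary of $\chi(\alpha')\in H^{r-1}(W^\circ\setminus\{u\},\CO)$ is a nonzero multiple of the image of $\eta$ in $H^r_{\{u\}\cup E}(W,\CO)$.

\smallskip
\noindent\textbf{Step 3.} We show that $\chi(\alpha')$ vanishes near $\Pi_W$. The open set $\{h\ne0\}\subset X\times\Af^r$ is affine and misses $Z$. On it, $\alpha$ is represented by an invertible matrix, that is, by a morphism to some $\mathrm{GL}_k$. On its inverse image in $W^\circ\times\Af^r$, the class $\ch(\alpha')$ is therefore pulled back from $H^{r-1}(\mathrm{GL}_k,\Omega^r)$. This group is zero, because $\mathrm{GL}_k$ is affine and $r\ge2$. Hence $\chi(\alpha')$ vanishes on
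$$W_1=\{w\in W^\circ:f(w)g(u)\ne1\}.$$
This open set contains $\Pi_W$. Its complement $E_1$ in $W$ contains $\{u\}\cup E$. By Step 2, the image of $\eta$ in $H^r_{E_1}(W,\CO)$ is zero.

\smallskip
\noindent\textbf{Step 4.} The form $\omega$ is regular on the neighbourhood $W\setminus\Pi_W$ of $E_1$. By excision, multiplication by $\omega$ defines a map
$$H^r_{E_1}(W,\CO)\to H^r_{E_1}(W,\Omega^r_W)\to H^r(W,\Omega^r_W)\cong\CC.$$
It sends $\eta$ to the fundamental class of the point $u$, which is nonzero. This contradicts Step 3.
\end{proof}

We pass from $z$ to a projective module by Boraty\'nski's construction \cite{Bor}. It rests on Suslin's theorem \cite{Sus}: if $(a_1,\dots,a_r)$ is a unimodular row over any commutative ring, then $(a_1,\dots,a_{r-1},a_r^{(r-1)!})$ is the first row of an invertible matrix.

\begin{theorem}\label{thm4}
There is a projective $R_r[T_1,\dots,T_r]$-module $P$ of rank $r$ that has no unimodular element and is free modulo $\mm$.
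\end{theorem}

\begin{proof}
The row $(T_1-x_1,\dots,T_r-x_r)$ is unimodular over $A_{fh}$. So the row
$$\rho=\big(T_1-x_1,\dots,T_{r-1}-x_{r-1},(T_r-x_r)^{(r-1)!}\big)$$
is the first row of an invertible matrix over $A_{fh}$. Use this matrix to glue $A_f^r$ and $A_h^r$. We obtain a projective module $P$ of rank $r$, together with a map $P\to A$ that is $\rho$ on $D(f)$ and the first projection on $D(h)$. Since $h\equiv1$ modulo $\mm$, the module $P/\mm P$ is free.

Let $I'$ be the image of $P\to A$. The Koszul complex of this map resolves $A/I'$, as one checks on the two open sets. Also $A/I'$ has a filtration with $(r-1)!$ quotients, each isomorphic to $A/I$. By Proposition \ref{class},
$$\sum_i(-1)^i[\textstyle\bigwedge^iP]=(r-1)!\,z\ne0.$$
If $P\cong P'\oplus A$, then $\bigwedge^iP\cong\bigwedge^iP'\oplus\bigwedge^{i-1}P'$, and this alternating sum is zero. So $P$ has no unimodular element.
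\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
For $d=n=1$, extend a non-free invertible module from a Dedekind domain. Otherwise put $r=d+n-1\ge2$, and let
$$R=\CC+\mm[T_1,\dots,T_{d-1}]\subset R_r[T_1,\dots,T_{d-1}].$$
The larger ring is normal and has the same fraction field as $R$. Since $\CC$ is integrally closed in $\CC[T_1,\dots,T_{d-1}]$, the domain $R$ is normal.

By Lemma \ref{bound}, $R[1/f]=F[T_1,\dots,T_{d-1}]$, and the only prime of $R$ containing $f$ is the maximal ideal $\mm[T_1,\dots,T_{d-1}]$. Hence $\dim R\le d$. This maximal ideal properly contains the contractions of the primes $(T_1,\dots,T_i)$ of $R[1/f]$, for $0\le i<d$. So $\dim R=d$.

The polynomial ring $R[T_d,\dots,T_r]$ has $n$ variables. It is the fibre product of $A$ and $\CC[T_d,\dots,T_r]$ over $A/\mm A=\CC[T_1,\dots,T_r]$. The module $P$ of Theorem \ref{thm4} is free modulo $\mm$. By Milnor patching \cite[\S2]{Mil}, it is the base change of a projective $R[T_d,\dots,T_r]$-module of rank $r$. A unimodular element of that module would give one of $P$.
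\end{proof}

\begin{remark}
(1) By Corollary \ref{semi}, all projective modules over $R_2[T]$ are free. By the proof of Theorem \ref{thm4}, there is a projective $R_2[T_1,T_2]$-module of rank two that is not even stably free. Thus the Quillen--Suslin theorem holds over one-dimensional normal local domains in one variable, and can fail in two. For Noetherian examples in higher dimension where $K_0$ changes only at the second variable, see \cite{CHWW2}.

(2) The bound in Theorem \ref{A}(3) is also attained, with $d=1$ and $n=r$. For the maximal ideal $I\subset A$ it gives $r+1$. If $I$ had $r$ generators, their Koszul complex would resolve $A/I$ and force $z=0$. So $d+n-1$ cannot be replaced by $d+n-2$ in that statement.

(3) Since $\CC\subset R_r\subset F$, we have $\dim_vR_r\le r$. Hence Theorem \ref{B} is sharp even among rings of Krull dimension one.

(4) We do not know whether the cancellation bound in Theorem \ref{A}(2) is optimal when $n\ge2$.
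\end{remark}

\begin{thebibliography}{99}

\bibitem{Ban} S.~Banerjee, \emph{Subrings of polynomial rings and the conjectures of Eisenbud and Evans}, arXiv preprint, January 2023.

\bibitem{BBS} S.~Banerjee, C.~Bhaumik and H.~P.~Sarwar, \emph{Efficient generation, unimodular element in a geometric subring of a polynomial ring}, arXiv:2301.11033.

\bibitem{BR} S.~M.~Bhatwadekar and A.~Roy, \emph{Some theorems about projective modules over polynomial rings}, J. Algebra 86 (1984), 150--158.

\bibitem{Bor} M.~Boraty\'nski, \emph{A note on set-theoretic complete intersection ideals}, J. Algebra 54 (1978), 1--5.

\bibitem{BC} J.~W.~Brewer and D.~L.~Costa, \emph{Projective modules over some non-Noetherian polynomial rings}, J. Pure Appl. Algebra 13 (1978), 157--163.

\bibitem{CLQ} T.~Coquand, H.~Lombardi and C.~Quitt\'e, \emph{Generating non-Noetherian modules constructively}, Manuscripta Math. 115 (2004), 513--520.

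\bibitem{CHSW} G.~Corti\~nas, C.~Haesemeyer, M.~Schlichting and C.~Weibel, \emph{Cyclic homology, cdh-cohomology and negative $K$-theory}, Ann. of Math. 167 (2008), 549--573.

\bibitem{CHWW} G.~Corti\~nas, C.~Haesemeyer, M.~E.~Walker and C.~Weibel, \emph{Bass' $NK$ groups and cdh-fibrant Hochschild homology}, Invent. Math. 181 (2010), 421--448.

\bibitem{CHWW2} G.~Corti\~nas, C.~Haesemeyer, M.~E.~Walker and C.~Weibel, \emph{A negative answer to a question of Bass}, Proc. Amer. Math. Soc. 139 (2011), 1187--1200.

\bibitem{EEC} D.~Eisenbud and E.~G.~Evans, \emph{Three conjectures about modules over polynomial rings}, Lecture Notes in Math. 311, Springer, 1973, 78--89.

\bibitem{Hei} R.~Heitmann, \emph{Generating non-Noetherian modules efficiently}, Michigan Math. J. 31 (1984), 167--180.

\bibitem{Hoc} M.~Hochster, \emph{Prime ideal structure in commutative rings}, Trans. Amer. Math. Soc. 142 (1969), 43--60.

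\bibitem{Jaf} P.~Jaffard, \emph{Th\'eorie de la dimension dans les anneaux de polyn\^omes}, M\'emor. Sci. Math. 146, Gauthier-Villars, 1960.

\bibitem{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem{Lam} T.~Y.~Lam, \emph{Serre's problem on projective modules}, Springer, 2006.

\bibitem{LS} Y.~Lequain and A.~Simis, \emph{Projective modules over $R[X_1,\dots,X_n]$, $R$ a Pr\"ufer domain}, J. Pure Appl. Algebra 18 (1980), 165--171.

\bibitem{Lin} H.~Lindel, \emph{Unimodular elements in projective modules}, J. Algebra 172 (1995), 301--319.

\bibitem{Mil} J.~Milnor, \emph{Introduction to algebraic $K$-theory}, Ann. of Math. Studies 72, Princeton University Press, 1971.

\bibitem{MK} N.~Mohan Kumar, \emph{On two conjectures about polynomial rings}, Invent. Math. 46 (1978), 225--236.

\bibitem{P} B.~Plumstead, \emph{The conjectures of Eisenbud and Evans}, Amer. J. Math. 105 (1983), 1417--1433.

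\bibitem{Q} D.~Quillen, \emph{Projective modules over polynomial rings}, Invent. Math. 36 (1976), 167--171.

\bibitem{Rao} R.~A.~Rao, \emph{A question of H.~Bass on the cancellative nature of large projective modules over polynomial rings}, Amer. J. Math. 110 (1988), 641--657.

\bibitem{Sat} A.~Sathaye, \emph{On the Forster--Eisenbud--Evans conjectures}, Invent. Math. 46 (1978), 211--224.

\bibitem{Sei} A.~Seidenberg, \emph{On the dimension theory of rings II}, Pacific J. Math. 4 (1954), 603--614.

\bibitem{Sus} A.~A.~Suslin, \emph{On stably free modules}, Mat. Sb. 102 (1977), 537--550.

\bibitem{Swa} R.~G.~Swan, \emph{On seminormality}, J. Algebra 67 (1980), 210--229.

\bibitem{TT} R.~W.~Thomason and T.~Trobaugh, \emph{Higher algebraic $K$-theory of schemes and of derived categories}, The Grothendieck Festschrift III, Birkh\"auser, 1990, 247--435.

\bibitem{Wei} C.~Weibel, \emph{The Hodge filtration and cyclic homology}, $K$-Theory 12 (1997), 145--164.

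\bibitem{Y1} I.~Yengui, \emph{The Hermite ring conjecture in dimension one}, J. Algebra 320 (2008), 437--441.

\bibitem{Y2} I.~Yengui, \emph{Stably free modules over $R[X]$ of rank $>\dim R$ are free}, Math. Comp. 80 (2011), 1093--1098.

\end{thebibliography}

\end{document}
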